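\documentclass[12pt,british]{article}

\usepackage{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\sone}{\mathbb{S}^1}
\newcommand{\pbar}{\overline{p}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Realising point-pushing subgroups by homeomorphisms, and the flatness of the Atiyah-Kodaira bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A surface bundle is said to be \emph{flat} if its monodromy lifts from the mapping class group of the fibre to the group of diffeomorphisms. Let $\Sigma$ be a closed, orientable surface of genus at least two, and let $p\in\Sigma$. Bestvina, Church and Souto proved that the point-pushing subgroup $\pi_1(\Sigma,p)$ of the mapping class group of $(\Sigma,p)$ cannot be realised by diffeomorphisms. They deduced that the Atiyah-Kodaira bundles of branching order at least three have no flat structure that is invariant under the deck transformations. We show that both conclusions are reversed when the regularity or the symmetry is given up. First, in every genus, the point-pushing subgroup is realised by bi-Lipschitz homeomorphisms that are smooth away from $p$. Secondly, every surface bundle that arises from a covering of $\Sigma\times\Sigma$ branched along the diagonal has an invariant topological flat structure. Finally, every such bundle is flat in the $C^\infty$ category. In particular, both fibrations of every Atiyah-Kodaira surface are flat. The construction uses the $2$-string braids traced out by a point and its image under a reflection of $\Sigma$.
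\end{abstract}

\section{Introduction}\label{introduction}

At the end of the 1960s, K.~Kodaira~\cite{Kod} and M.~F.~Atiyah~\cite{Ati} found the first surface bundles over surfaces whose total spaces have non-zero signature. These \emph{Atiyah-Kodaira bundles} are branched coverings of products of two curves, and they have since been the standard examples on which questions about surface bundles are tested. One such question is that of flatness.

Unless stated otherwise, our surfaces are connected and oriented, and homeomorphisms preserve orientation. Let $E\to B$ be a bundle whose fibre $F$ is a closed surface of genus at least two, and let $\Mod(F)$ be the mapping class group of $F$. The bundle is \emph{flat} (resp.\ \emph{topologically flat}) if its monodromy $\pi_1(B)\to\Mod(F)$ lifts to the group $\Diff(F)$ of $C^\infty$ diffeomorphisms (resp.\ to $\Homeo(F)$). Equivalently, $E$ carries a smooth (resp.\ topological) foliation complementary to the fibres, which we call a \emph{flat structure}.

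S.~Morita showed that there are non-flat surface bundles over bases of high dimension~\cite{Mor}, and V.~Markovic that $\Mod(F)$ itself does not lift to $\Homeo(F)$ if the genus is large enough~\cite{Mar}. When $B$ is a closed surface, much less is known. D.~Kotschick and S.~Morita proved that every bundle becomes flat after a fibre sum with a trivial bundle over a surface of sufficiently large genus, and they raised the question of whether this stabilisation is necessary~\cite{KM}. We refer to~\cite{MT} for a survey.

The main evidence that it might be necessary comes from braids. Let $\Sigma$ be a closed surface of genus $g\geq 2$, let $p\in\Sigma$, and let $\Delta\subset\Sigma\times\Sigma$ be the diagonal. The monodromy of the projection of the pair $(\Sigma\times\Sigma,\Delta)$ onto the first factor is the \emph{point-pushing homomorphism} $\Push\colon\pi_1(\Sigma,p)\to\Mod(\Sigma,p)$. M.~Bestvina, T.~Church and J.~Souto proved that $\Push$ does not lift to the group of $C^1$ diffeomorphisms that fix $p$~\cite{BCS}. They deduced that an Atiyah-Kodaira bundle obtained from a cyclic branched covering of order $k\geq3$ has no smooth flat structure that is invariant under the deck transformations. Related restrictions on closed leaves are given in~\cite{Bow}, and non-realisation theorems for braid groups on more strings in~\cite{Chen,ST}.

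The results of~\cite{BCS} leave two problems, which to the best of our knowledge have remained open: \emph{does $\Push$ lift to the group of homeomorphisms that fix $p$, and are the Atiyah-Kodaira bundles flat if no symmetry is required?} In this paper, we show that the answer to both is yes.

\begin{theorem}\label{PUSH}
Let $\Sigma$ be a closed surface of genus $g\geq2$, and let $p\in\Sigma$. There is a homomorphism $\rho\colon\pi_1(\Sigma,p)\to\Homeo(\Sigma,p)$ such that the mapping class of $\rho(\gamma)$ is $\Push(\gamma)$ for all $\gamma$. Moreover, each $\rho(\gamma)$ is bi-Lipschitz, and restricts to a $C^\infty$ diffeomorphism of $\Sigma\setminus\{p\}$.
\end{theorem}

By~\cite{BCS}, `bi-Lipschitz' cannot be replaced by `$C^1$'.

We say that a smooth bundle $E\to B$, whose base and fibre are closed surfaces, is of \emph{diagonal type} if there exist a closed surface $\Sigma$ of genus at least two, a finite unbranched covering $u\colon B\to\Sigma$, and a finite branched covering $v\colon E\to B\times\Sigma$ over $B$ whose branch locus is contained in the graph $\Delta_u$ of $u$. The Atiyah-Kodaira bundles are of this type, as are the diagonal double Kodaira fibrations of A.~Causin and F.~Polizzi~\cite{CP} (see Section~\ref{sec_smooth}).

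\begin{theorem}\label{TOPFLAT}
Every bundle of diagonal type has a topological flat structure that is invariant under all deck transformations of $v$, and for which $v^{-1}(\Delta_u)$ is a union of leaves. In particular, $\Sigma\times\Sigma\to\Sigma$ has a topological flat structure of which the diagonal is a leaf.
\end{theorem}

If we give up the symmetry, the flat structure may be made smooth.

\begin{theorem}\label{FLAT}
Every bundle of diagonal type is flat. In particular, both fibrations of every Atiyah-Kodaira surface admit $C^\infty$ flat structures.
\end{theorem}

No stabilisation or passage to a finite covering is involved. For instance, Theorem~\ref{FLAT} applies to the classical bundle of signature $256$ with fibre of genus $6$ and base of genus $129$~\cite{Hir}. We do not decide whether every surface bundle over a surface is flat.

The proof bears some resemblance to the method of D.~L.~Gon\c{c}alves, J.~Guaschi and V.~C.~Laass for the Borsuk-Ulam problem~\cite{GGL}. To a map $f$ and an involution $\tau$, they associate the equivariant map $x\mapsto(f(x),f(\tau(x)))$ into the configuration space of two points. This turns their problem into equations in the $2$-string braid group, the simplest of which says that a braid exchanging the two strings commutes with a pure braid. In our setting, the analogue of $f$ is the identity, and that of $\tau$ is a \emph{reflection} of $\Sigma$. Near a circle of fixed points of $\tau$, the two strings are parallel, so the half twist that exchanges them commutes with the braid that they trace out. It turns out that to lift $\Push$, it is enough to solve these commutation equations with homeomorphisms in place of braids. This is a problem about the fundamental group of one half of $\Sigma$, which is free.

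We use two known ideas. The Euler number that is the obstruction in~\cite{BCS} is carried in our construction by a contraction and a homeomorphism that commutes with it, as in an example of Bestvina described by D.~Calegari~\cite{Cal}. To remove singularities, we use a displacement argument of the kind found in~\cite{BIP,Mat}. A mirror-symmetric monodromy also appears, for a different purpose, in an example of H.~Endo~\cite{Hil}.

The rest of the paper is organised as follows. In Section~\ref{generalities}, we recall some standard facts, and in Proposition~\ref{criterion} we give a criterion for $\Push$ to lift. Section~\ref{sec_local} is devoted to two local modifications of a group action, Lemma~\ref{simplify} and Proposition~\ref{smoothing}. In Section~\ref{sec_half}, we construct an action that satisfies the criterion. Theorems~\ref{PUSH} and~\ref{TOPFLAT} are proved in Section~\ref{sec_top}, and Theorem~\ref{FLAT} in Section~\ref{sec_smooth}.

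\section{Preliminaries and generalities}\label{generalities}

We write $[a,b]=aba^{-1}b^{-1}$, and we compose paths from right to left, as we do maps. `Smooth' means $C^\infty$, and a homeomorphism is said to be smooth on an open set if it restricts to a diffeomorphism from that set onto its image. We shall use the following classical results.

\begin{theorem}\label{classical}
Let $F$ be a closed surface of genus at least two.
\begin{enumerate}[(a)]
\item\label{cl_a} \emph{(\cite{EE,Ham})} The identity components of $\Diff(F)$, $\Homeo(F)$ and $\Homeo(F,p)$ are weakly contractible. So a bundle over a surface with one of these structure groups is determined up to isomorphism by its monodromy.
\item\label{cl_b} \emph{(\cite{Sma,Thu})} Every compactly-supported diffeomorphism of an open disc is a product of commutators of such diffeomorphisms.
\end{enumerate}
\end{theorem}

Let $\Sigma$ be a closed surface of genus $g\geq2$, and let $\Homeo_0(\Sigma)$ be the group of homeomorphisms that are isotopic to the identity. If $f\in\Homeo_0(\Sigma)$ and $x\in\Sigma$, an isotopy from the identity to $f$ moves $x$ along a path from $x$ to $f(x)$. Since $\pi_1(\Sigma)$ has trivial centre, the homotopy class of this path does not depend on the isotopy. We call it the \emph{track} of $f$ at $x$, and denote it by $\tr_x(f)$. We have:
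\begin{equation}\label{cocycle}
\tr_x(ff')=\tr_{f'(x)}(f)\cdot\tr_x(f').
\end{equation}
By the definition of $\Push$, if $f\in\Homeo_0(\Sigma)$ fixes $p$, then its class in $\Mod(\Sigma,p)$ is $\Push(\tr_p(f))$ (see~\cite[Section~4.2]{FM}).

Let $Q$ be a compact surface of genus one with $r=g-1$ boundary circles $\partial_1,\ldots,\partial_r$. Its double has genus $g$, and we identify it with $\Sigma$. So $\Sigma=Q\cup\tau(Q)$, where $\tau$ is an orientation-reversing involution whose fixed set is $\partial Q$. We take $p$ in the interior of $Q$, and we set $\pbar=\tau(p)$. Let $\sigma_1,\ldots,\sigma_r$ be embedded arcs in $Q$, disjoint except at $p$, where $\sigma_j$ runs from $p$ to $\partial_j$. We define:
\[
x_j=\sigma_j^{-1}\,\partial_j\,\sigma_j\in\pi_1(Q,p)
\qquad\text{and}\qquad
\delta_j=\tau(\sigma_j)^{-1}\,\sigma_j .
\]
Thus $\delta_j$ is an embedded arc from $p$ to $\pbar$.

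On the interior of $Q$, the map $x\mapsto(x,\tau(x))$ takes its values in the configuration space $(\Sigma\times\Sigma)\setminus\Delta$, and so it induces a homomorphism from $\pi_1(Q,p)$ to the pure $2$-string braid group of $\Sigma$. In the following criterion, condition~(i) says that $\psi$ realises these braids. Condition~(ii) ensures that $\psi(x_j)$ commutes with a half twist along $\delta_j$.

\begin{proposition}\label{criterion}
Let $\psi\colon\pi_1(Q,p)\to\Homeo_0(\Sigma)$ be a homomorphism such that:
\begin{enumerate}[(i)]
\item for all $\gamma$, $\psi(\gamma)$ fixes $p$ and $\pbar$, $\tr_p(\psi(\gamma))=\gamma$ and $\tr_{\pbar}(\psi(\gamma))=\tau(\gamma)$;
\item for all $j$, $\psi(x_j)$ is the identity on an open disc $W_j$ that contains $\delta_j$.
\end{enumerate}
For each $j$, let $s_j$ be a diffeomorphism with compact support in $W_j$ that exchanges $p$ and $\pbar$. Then $\Push$ lifts to a homomorphism $\pi_1(\Sigma,p)\to\Homeo(\Sigma,p)$ whose image fixes $\pbar$ and is contained in the group generated by $s_1,\ldots,s_r$ and the image of $\psi$.
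\end{proposition}

\begin{proof}
Let $\Pi$ be the fundamental groupoid of $\Sigma$ on the set $\{p,\pbar\}$. By van Kampen's theorem, $\Pi$ is generated by the groups $\pi_1(Q,p)$ and $\pi_1(\tau(Q),\pbar)$ and the arrows $\delta_1,\ldots,\delta_r$, subject to the relations:
\begin{equation}\label{vankampen}
\delta_j\,x_j\,\delta_j^{-1}=\tau(x_j),\qquad j=1,\ldots,r.
\end{equation}
For $\gamma\in\pi_1(Q,p)$, set:
\[
\Psi(\gamma)=\psi(\gamma),\qquad \Psi(\tau(\gamma))=\psi(\gamma),\qquad \Psi(\delta_j)=s_j.
\]
By~(ii), $s_j\psi(x_j)s_j^{-1}=\psi(x_j)$. So the relations~(\ref{vankampen}) are respected, and $\Psi$ extends to a morphism from $\Pi$ to the group $\Homeo_0(\Sigma)$. Its values preserve the set $\{p,\pbar\}$.

We claim that if $c$ is an arrow of $\Pi$ with origin $x$, then $\tr_x(\Psi(c))=c$. For $c=\gamma$ and $c=\tau(\gamma)$, this is condition~(i). For $c=\delta_j$, it holds because $s_j$ is isotopic to the identity with support in the disc $W_j$. By~(\ref{cocycle}), the property is preserved by composition and inversion, which proves the claim. So the restriction of $\Psi$ to $\pi_1(\Sigma,p)$ fixes $p$, hence also $\pbar$, and it lifts $\Push$.
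\end{proof}

\section{Group actions near a fixed point}\label{sec_local}

Let $o$ be an interior point of a smooth surface $F$. A \emph{polar chart} at $o$ is a diffeomorphism $(\theta,t)$ from a punctured closed disc about $o$ onto $\sone\times(-\infty,0]$, with $t\to-\infty$ at $o$. We write $D(s)$ for the disc $\{t\leq s\}\cup\{o\}$. The coordinate $z=e^{t+i\theta}$ defines a smooth structure near $o$ that agrees with that of $F$ away from $o$.

A homeomorphism $f$ that fixes $o$ is said to be \emph{levelled at $o$, of step $n\in\z$}, if near $o$ it has the form:
\begin{equation}\label{levelled}
f(\theta,t)=(f_t(\theta),\,t-n),
\end{equation}
where $(f_t)$ is a smooth family of orientation-preserving diffeomorphisms of $\sone$. The levelled homeomorphisms form a group, on which the step is a homomorphism. The following lemma says that near $o$, a contraction allows us to transfer the whole of a surface relation to a single commutator.

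\begin{lemma}\label{simplify}
Let $a,b,c_1,\ldots,c_m$ be homeomorphisms of $F$ that are levelled at $o$, where $a$ has step $n>0$ and the others have step $0$. Suppose that $[a,b]\,w=1$, where $w$ is a word in $c_1,\ldots,c_m$. Let $D(t_0)$ be a disc on which they all have the form~(\ref{levelled}). Then they may be modified inside $D(t_0)$, preserving this form, their steps and the relation, so that near $o$:
\[
a(\theta,t)=(\theta,t-n),\quad\text{and each $c_i$ is the identity.}
\]
If $c_i$ is the identity on a sector $I\times(-\infty,t_0]$, where $I\subset\sone$ is an interval, then this remains true after the modification.
\end{lemma}

\begin{proof}
Let $t_1=t_0-2n$, and let $\lambda\colon\real\to[0,1]$ be a smooth function that is equal to $0$ for $t\geq t_1-1$ and to $1$ for $t\leq t_1-2$. For each $f\in\{a,c_1,\ldots,c_m\}$, lift $(f_t)$ to a smooth family $(\widetilde f_t)$ of diffeomorphisms of $\real$. If $f$ is the identity on a given sector, we take the lift that fixes the preimage of $I$. Now replace $\widetilde f_t$ by $(1-\lambda(t))\widetilde f_t+\lambda(t)\operatorname{Id}$. This defines homeomorphisms $a',c_1',\ldots,c_m'$ that have the required form, and that agree with $a,c_1,\ldots,c_m$ outside $D(t_1)$. Let $w'$ be the word $w$ evaluated on the $c_i'$.

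The relation $[a,b]w=1$ is equivalent to $b=waba^{-1}$. We define:
\[
b_0=b,\qquad b_{k+1}=w'a'\,b_k\,a'^{-1}.
\]
If $x\notin D(t_1)$, then $a'^{-1}(x)=a^{-1}(x)$, and the points $ba^{-1}(x)$ and $aba^{-1}(x)$ lie outside $D(t_1)$. So $b_1=b_0$ outside $D(t_1)$. Since $a'(D(s))=D(s-n)$ for $s\leq t_0$, it follows by induction that $b_{k+1}=b_k$ outside $D(t_1-kn)$, and that each $b_k$ has the form~(\ref{levelled}) with step $0$ on $D(t_0)$.

The sequence $(b_k)$ is thus eventually constant outside any neighbourhood of $o$. Its limit $b'$ agrees with $b$ outside $D(t_1)$, and has the form~(\ref{levelled}) with step $0$ on $D(t_0)$. In particular, $b'$ is a homeomorphism. It satisfies $b'=w'a'b'a'^{-1}$, that is, $[a',b']w'=1$.
\end{proof}

We now show that a singular point of this kind may be removed, provided that we no longer require it to be fixed.

\begin{lemma}\label{smoothing_fixed}
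Let $\pi$ be the fundamental group of a closed surface of genus $h\geq2$, and let $\rho\colon\pi\to\Homeo(F)$ be an action by homeomorphisms that are levelled at $o$, not all of step $0$. Let $S\subset\pi$ be finite, and let $V$ be a sufficiently small disc about $o$. Then there is an action $\rho'$ of $\pi$ on $F$ such that for all $\gamma\in S$, $\rho'(\gamma)$ agrees with $\rho(\gamma)$ outside a compact subset of the interior of $V$, and is smooth on the interior of $V$ with respect to the coordinate $z$.
\end{lemma}

\begin{proof}
The mapping class group of a closed surface acts transitively on the primitive classes of its first cohomology group~\cite[Chapter~6]{FM}. So we may choose generators of $\pi$, with relation $[a_1,b_1]\cdots[a_h,b_h]=1$, such that $a_1$ has step $n>0$ and the others have step $0$. It suffices to modify these generators in an arbitrarily small disc about $o$ so that they become smooth there. Indeed, they fix $o$, and the elements of $S$ are finitely many words in them.

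We denote the generators and their images by the same letters, and we write $a=a_1$, $b=b_1$ and $w=[a_2,b_2]\cdots[a_h,b_h]$. By Lemma~\ref{simplify}, we may suppose that on a small disc $D_0=D(s)$, we have $a(z)=e^{-n}z$, the map $b$ has the form~(\ref{levelled}), and $a_i$ and $b_i$ are the identity for $i\geq2$. Let $D_k=a^k(D_0)$ for $k\geq0$. Note that $b=aba^{-1}$ on $D_1$. The only generator that may fail to be smooth at $o$ is $b$.

\medskip
\noindent\emph{Step 1: truncation of $b$.} By the interpolation used in the proof of Lemma~\ref{simplify}, there is a homeomorphism $b^*$ that agrees with $b$ outside $D_1$, has the form~(\ref{levelled}) with step $0$ on $D_0$, and is the identity near $o$. Then $T^*=[a,b^*]\,w$ is a diffeomorphism with support in $D_1$. By Theorem~\ref{classical}(\ref{cl_b}), it is a product of $m$ commutators of diffeomorphisms supported in the interior of $D_0$, for some $m\geq1$.

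To make room, we move the truncation further in. Let $N=m+1$, and let $\beta$ be equal to $a^Nb^*a^{-N}$ on $D_N$, and to $b$ elsewhere. The two definitions agree on $D_N\setminus D_{N+1}$. So $\beta$ is smooth on $D_0$, and it preserves the coordinate $t$. The diffeomorphism
\[
T=[a,\beta]\,w=a^NT^*a^{-N}
\]
is a product of $m$ commutators of diffeomorphisms supported in $D_N$.

\medskip
\noindent\emph{Step 2: reduction to one commutator.} Let $U$ be a closed disc in the interior of the annulus $D_{N-1}\setminus D_N$, and for $0\leq i\leq m$, let $U_i=a^{-i}(U)$. Then $U_i$ and $\beta(U_i)$ lie in the interior of $D_{N-1-i}\setminus D_{N-i}$. Let $\kappa$ be a diffeomorphism supported in the interior of $D_{N-1}$ such that $\kappa(D_N)\subset\beta(U)$. Then:
\[
\beta^{-1}\kappa\,T^{-1}\kappa^{-1}\beta=d_1\cdots d_m,
\]
where each $d_i$ is a commutator of two diffeomorphisms supported in $U$. Let
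\[
\Phi=\prod_{i=1}^m a^{-i}\,(d_i\cdots d_m)\,a^{i}.
\]
The $i$\textsuperscript{th} factor is supported in $U_i$. It follows that $[a,\Phi]$ is equal to $d_1\cdots d_m$ on $U_0$, to $a^{-i}d_i^{-1}a^i$ on $U_i$ for $1\leq i\leq m$, and to the identity elsewhere. Now $[a,\beta\Phi]=[a,\beta]\cdot\beta[a,\Phi]\beta^{-1}$, and $w$ commutes with every homeomorphism supported in $D_0$. Hence:
\begin{equation}\label{onecommutator}
[a,\beta\Phi]\,w=[T,\kappa]\cdot\prod_{i=1}^m\beta a^{-i}d_i^{-1}a^i\beta^{-1}.
\end{equation}
The factors on the right are commutators of diffeomorphisms supported in the pairwise disjoint discs $D_{N-1},\beta(U_1),\ldots,\beta(U_m)$ respectively. So their product is a single commutator $[X,Y]$, where $X$ and $Y$ are diffeomorphisms supported in $D_0$.

\medskip
\noindent\emph{Step 3: use of the second handle.} Replace $b_1$ by $\beta\Phi$, $a_2$ by $a_2Y$ and $b_2$ by $b_2X$. Since $X$ and $Y$ commute with $a_i$ and $b_i$ for all $i\geq2$, this changes $w$ into $w\,[Y,X]$. By~(\ref{onecommutator}), the new generators satisfy the relation of $\pi$, and they are all smooth on $D_0$.
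\end{proof}

\begin{proposition}\label{smoothing}
Let $\pi$ be the fundamental group of a closed surface of genus at least two, and let $\rho$ be an action of $\pi$ on a closed surface $F$ by homeomorphisms that are smooth outside a finite invariant set $O$. Suppose that for each $o\in O$, the elements of the stabiliser of $o$ are levelled at $o$ in some polar chart, and are not all of step $0$. Then the homomorphism $\pi\to\Mod(F)$ induced by $\rho$ lifts to $\Diff(F)$.
\end{proposition}

\begin{proof}
Choose a finite presentation of $\pi$ with a symmetric generating set, and include the words $\gamma\gamma^{-1}$ among the relators. We treat the orbits in $O$ one at a time. Let $O'$ be the orbit of a point $o\in O$, and let $\pi'$ be the stabiliser of $o$. As a subgroup of finite index, $\pi'$ is the fundamental group of a closed surface of genus at least two. For each $x\in O'$, choose $\gamma_x\in\pi$ that sends $o$ to $x$, and for $\gamma\in\pi$, let:
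\[
\epsilon(\gamma,x)=\gamma_{\gamma x}^{-1}\,\gamma\,\gamma_x\in\pi',
\qquad\text{so that}\qquad
\epsilon(\gamma\eta,x)=\epsilon(\gamma,\eta x)\,\epsilon(\eta,x).
\]
Let $S$ be the finite set of the elements $\epsilon(\gamma,x)$, where $\gamma$ is represented by a subword of a relator, and let $\rho'$ be the action of $\pi'$ given by Lemma~\ref{smoothing_fixed}. For these $\gamma$, we set:
\[
\widehat\rho(\gamma)=\rho(\gamma)\prod_{x\in O'}
\rho(\gamma_x)\,\rho(\epsilon(\gamma,x))^{-1}\rho'(\epsilon(\gamma,x))\,\rho(\gamma_x)^{-1}.
\]
The factor indexed by $x$ is supported in $\rho(\gamma_x)(V)$. We take $V$ so small that factors located at different points of $O'$ have disjoint supports, even after conjugation by the image of a subword of a relator. Collecting the factors located at each point, and using the identity for $\epsilon$, we obtain $\widehat\rho(\gamma)\widehat\rho(\eta)=\widehat\rho(\gamma\eta)$ whenever $\gamma\eta$ is such a subword. Since $\epsilon(1,x)=1$, the relators are satisfied, and so $\widehat\rho$ defines an action of $\pi$.

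Equip a neighbourhood of each $x\in O'$ with the coordinate $z\circ\rho(\gamma_x)^{-1}$. This does not change the smooth structure away from $O'$. If $\gamma$ is a generator, then near $x$ we have:
\[
\widehat\rho(\gamma)=\rho(\gamma_{\gamma x})\,\rho'(\epsilon(\gamma,x))\,\rho(\gamma_x)^{-1}.
\]
So $\widehat\rho$ is smooth outside $O\setminus O'$, and its germs at the points of $O\setminus O'$ are those of $\rho$. Each generator has been altered only on a disjoint union of discs, so its mapping class is unchanged.

After treating all of the orbits, we obtain an action that is smooth for some smooth structure on $F$. Any two smooth structures on $F$ are related by a homeomorphism that is isotopic to the identity, and conjugating by it gives the required lift.
\end{proof}

\section{The action of the fundamental group of $Q$}\label{sec_half}

In this section, we construct a homomorphism $\psi$ that satisfies the hypotheses of Proposition~\ref{criterion}. Fix a smooth coordinate $z=e^{t+i\theta}$ centred at $p$. It provides a polar chart at $p$, and $(\theta,t)\mapsto\tau(-\theta,t)$ provides one at $\pbar$. Let $Q^\circ$ be the complement in $Q$ of the interior of $D(0)$. We fix collars of the boundary circles of $Q^\circ$, using the coordinate $t$ along $\partial D(0)$, and a coordinate that changes sign under $\tau$ along $\partial Q$.

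A diffeomorphism of $Q^\circ$ that preserves each boundary circle is said to be of \emph{product form} if near each such circle it is the product of a diffeomorphism of the circle with the identity in the collar coordinate. It then extends over $D(0)$ by the formula $(\theta,t)\mapsto(f(\theta),t)$, and the extension is smooth away from $p$. We call a homeomorphism of $Q$ obtained in this way \emph{conical}.

\begin{lemma}\label{bands}
For a suitable choice of the arcs $\sigma_1,\ldots,\sigma_r$, radial in $D(0)$, there is an action $\psi_0$ of $\pi_1(Q,p)$ on $Q$ by conical homeomorphisms such that:
\begin{enumerate}[(a)]
\item $\psi_0(\gamma)$ is the end of an isotopy of $Q$ that starts at the identity and moves $p$ along a loop representing $\gamma$ (the isotopy may move the points of $\partial Q$);
\item $\psi_0(x_j)$ is the identity on a neighbourhood of $\sigma_j\cap Q^\circ$ in $Q^\circ$, and hence on a sector of $D(0)$ about $\sigma_j\cap D(0)$.
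\end{enumerate}
\end{lemma}

\begin{proof}
Cut $Q$ along disjoint proper arcs $e_1,\ldots,e_{r+1}$ that avoid $D(0)$ so as to obtain a polygon $R$. The sides of $R$ are alternately copies $e_i^-,e_i^+$ of the $e_i$ and pieces of $\partial Q$. We call the latter \emph{segments}. The group $\pi_1(Q,p)$ is freely generated by the loops $\gamma_i$, where $\gamma_i$ leaves $R$ through $e_i^-$ and returns through $e_i^+$.

For each segment $S$, choose an arc $\sigma_S$ in $R$ from $p$ to an interior point of $S$. We take these arcs to be disjoint except at $p$, and radial in $D(0)$ and in the collars. Thicken the arcs $\sigma_S\cap Q^\circ$ to pairwise disjoint bands, parametrised by orientation-preserving embeddings
\[
\beta_S\colon[-1,1]\times[0,1]\longrightarrow Q^\circ
\]
that start on $\partial D(0)$ and respect the collar structures near both ends.

Fix $i$. Let $S_1,S_2$ be the two segments adjacent to $e_i^-$, and let $S_1',S_2'$ be those adjacent to $e_i^+$, where $S_k$ and $S_k'$ meet at the $k$\textsuperscript{th} endpoint of $e_i$. The proper arc $\sigma_{S_1}\cup\sigma_{S_2}$ passes through $p$, and is parallel in $R$ to $e_i^-$. Similarly, $\sigma_{S_1'}\cup\sigma_{S_2'}$ is parallel to $e_i^+$. Slide the first arc onto $e_i$, and from there onto the second arc, keeping its endpoints on $\partial Q$ and moving $p$ along $\gamma_i$. Extending this to an isotopy of $Q$, we obtain a homeomorphism $g_i$ that fixes $p$ and sends $\sigma_{S_k}$ to $\sigma_{S_k'}$ for $k=1,2$.

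The bands of $S_1$ and $S_2$ are disjoint, as are those of $S_1'$ and $S_2'$. So by the uniqueness of collars and of tubular neighbourhoods, after a further isotopy that fixes $p$, we may suppose that $g_i$ is conical and that:
\begin{equation}\label{bandmatch}
g_i\circ\beta_{S_k}=\beta_{S_k'},\qquad k=1,2.
\end{equation}
We define $\psi_0$ on the free generators by $\psi_0(\gamma_i)=g_i$. Then (a) holds.

Let $S^0,S^1,\ldots,S^l=S^0$ be the segments of $\partial_j$ in cyclic order, and take $\sigma_j=\sigma_{S^0}$. The loop that runs out along $\sigma_{S^k}$, passes along $\partial_j$ to the next segment, and returns along $\sigma_{S^{k+1}}$ is one of the $\gamma_i^{\pm1}$. By~(\ref{bandmatch}), its image under $\psi_0$ carries $\beta_{S^k}$ to $\beta_{S^{k+1}}$. The product of these $l$ loops is $x_j$. Hence $\psi_0(x_j)\circ\beta_{S^0}=\beta_{S^0}$, which proves~(b).
\end{proof}

The homeomorphisms $\psi_0(x_j)$ are not yet the identity on a whole neighbourhood of $p$. To achieve this, we use the handle of $Q$.

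\begin{proposition}\label{half_action}
There is a homomorphism $\psi\colon\pi_1(Q,p)\to\Homeo_0(\Sigma)$ that satisfies conditions~(i) and~(ii) of Proposition~\ref{criterion}. Its values are bi-Lipschitz, smooth outside $\{p,\pbar\}$, and levelled at $p$ and at $\pbar$. One of them has step $1$ at both points.
\end{proposition}

\begin{proof}
Cutting $Q$ along $\sigma_1,\ldots,\sigma_r$ gives a torus with one hole. So if the $\partial_j$ are suitably numbered and oriented, there is a presentation:
\[
\pi_1(Q,p)=\langle\,\alpha,\beta,x_1,\ldots,x_r\mid[\alpha,\beta]\,x_1\cdots x_r=1\,\rangle .
\]
Let $\phi$ be a homeomorphism of $Q$ that is the identity outside $D(-1)$ and is given on $D(0)$ by $(\theta,t)\mapsto(\theta,\varphi(t))$, where $\varphi$ is a diffeomorphism of $(-\infty,0]$ such that $\varphi(t)=t-1$ for $t\leq-2$. Then $\phi$ commutes with every conical homeomorphism. So the homeomorphisms
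\[
a=\psi_0(\alpha)\,\phi,\qquad b=\psi_0(\beta),\qquad c_j=\psi_0(x_j)
\]
satisfy $[a,b]\,c_1\cdots c_r=1$. They are levelled at $p$, where $a$ has step $1$ and the others have step $0$.

Modify them as in Lemma~\ref{simplify}, and let $\psi_1$ be the resulting action of $\pi_1(Q,p)$ on $Q$. The generators have been changed only inside $D(0)$, and they still fix $p$. So by Alexander's trick, Lemma~\ref{bands}(a) also holds for $\psi_1$. Further, $\psi_1(x_j)$ is the identity on the band about $\sigma_j$, on the corresponding sector, and near $p$. It is thus the identity on a neighbourhood of the whole of $\sigma_j$ in $Q$.

Near $p$, we now have $a(z)=z/e$, and $b$ commutes with $a$. So near $p$, the derivatives of $b$ and $b^{-1}$ are invariant under $z\mapsto z/e$. They are continuous away from $p$, and are therefore bounded. Hence all of the generators are bi-Lipschitz.

Let $\psi(\gamma)$ be equal to $\psi_1(\gamma)$ on $Q$, and to $\tau\psi_1(\gamma)\tau$ on $\tau(Q)$. It is smooth along $\partial Q$ because of the product form. Doubling the isotopy of Lemma~\ref{bands}(a) gives an isotopy of $\Sigma$ from the identity to $\psi(\gamma)$ that moves $p$ along $\gamma$ and $\pbar$ along $\tau(\gamma)$, which proves condition~(i). Since $\delta_j=\sigma_j\cup\tau(\sigma_j)$, condition~(ii) and the remaining assertions follow by symmetry.
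\end{proof}

\section{Proof of Theorems~\ref{PUSH} and~\ref{TOPFLAT}}\label{sec_top}

We prove Theorem~\ref{PUSH} in a slightly more precise form, which will be needed in Section~\ref{sec_smooth}.

\begin{proposition}\label{push_precise}
There is a lift $\rho\colon\pi_1(\Sigma,p)\to\Homeo(\Sigma,p)$ of $\Push$ whose values are bi-Lipschitz, smooth outside $p$ and levelled at $p$, and are not all of step $0$.
\end{proposition}

\begin{proof}
Let $\psi$ be as in Proposition~\ref{half_action}. In Proposition~\ref{criterion}, choose the diffeomorphisms $s_j$ so that near $p$ and near $\pbar$, they are given by the identity in the two polar charts. We obtain a lift $\rho_0$ of $\Push$ that fixes $p$ and $\pbar$. Each of its values is a product of the $s_j^{\pm1}$ and of values of $\psi$. So it is bi-Lipschitz, smooth outside $\{p,\pbar\}$, and levelled at both points. As $\rho_0$ agrees with $\psi$ on $\pi_1(Q,p)$, one of its values has step $1$ at both points.

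Apply Lemma~\ref{smoothing_fixed} with $o=\pbar$, and with $S$ a finite generating set of $\pi_1(\Sigma,p)$. The coordinate $z$ at $\pbar$ is a smooth coordinate of $\Sigma$, so the resulting action $\rho$ is smooth outside $p$. The generators have been altered only on a small disc about $\pbar$. Thus neither their germs at $p$ nor their classes in $\Mod(\Sigma,p)$ have changed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{PUSH}]
This is contained in Proposition~\ref{push_precise}.
\end{proof}

\begin{remark}
If the action were $C^1$, its derivative at $p$ would give a flat linear structure on the normal bundle of $\Delta$. This bundle has Euler number $2-2g$, which Milnor's inequality forbids; that is the argument of~\cite{BCS}. There is no such inequality for germs of homeomorphisms, since the maps $(\theta,t)\mapsto(\theta,t-1)$ and $(\theta,t)\mapsto(\theta+2\pi kt,t)$ commute and have Euler number $\pm k$ for every $k\in\z$~\cite{Cal}.
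\end{remark}

\begin{proof}[Proof of Theorem~\ref{TOPFLAT}]
Let $E\to B$ be of diagonal type, with $u$ and $v$ as in the introduction. Choose a base point of $B$ above $p$, and let $F$ be the fibre of $E$ above it. The monodromy of the pair $(B\times\Sigma,\Delta_u)\to B$ is $\Push\circ\,u_\#$, and this lifts to the action $\rho\circ u_\#$, where $\rho$ is as in Proposition~\ref{push_precise}. By Theorem~\ref{classical}(\ref{cl_a}), there is an isomorphism of bundles of pairs:
\[
(B\times\Sigma,\Delta_u)\cong\bigl(\widetilde B\times\Sigma,\ \widetilde B\times\{p\}\bigr)/\pi_1(B),
\]
where $\widetilde B$ is the universal covering of $B$.

Pull back $v$ to $\widetilde B\times\Sigma$. We obtain a covering branched along $\widetilde B\times\{p\}$. Since $\widetilde B$ is contractible, it is the product of $\widetilde B$ with the branched covering $v_F\colon F\to\Sigma$. The group $\pi_1(B)$ acts on $\widetilde B\times F$ with quotient $E$, and this action covers its action on $\widetilde B\times\Sigma$. The sets $\widetilde B\times\{y\}$, $y\in F$, are the components of the preimages of the sets $\widetilde B\times\{x\}$, $x\in\Sigma$. So they are permuted by $\pi_1(B)$, and also by the deck transformations of $v$. Their images in $E$ are the leaves of the required flat structure. Its holonomy is an action $\widetilde\rho\colon\pi_1(B)\to\Homeo(F)$ that lifts the monodromy of $E$, and that satisfies:
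\begin{equation}\label{lifted}
v_F\circ\widetilde\rho(\gamma)=\rho(u_\#(\gamma))\circ v_F\qquad\text{for all $\gamma\in\pi_1(B)$.}\qedhere
\end{equation}
\end{proof}

\section{Proof of Theorem~\ref{FLAT}}\label{sec_smooth}

We first check that the examples mentioned in the introduction are of diagonal type. Let $X$ be connected, and let $X\to\Sigma\times\Sigma$ be a finite covering branched along $\Delta$, such as those constructed in~\cite{CP}. Its composition with either projection is a locally-trivial fibration. Taking the components of the fibres, this fibration factors as $X\to B\to\Sigma$, where $X\to B$ has connected fibres and $u\colon B\to\Sigma$ is a finite unbranched covering. The induced map $X\to B\times\Sigma$ is branched only along $\Delta_u$. So both of the fibrations of $X$ obtained in this way are of diagonal type.

The constructions of Kodaira, Atiyah and Hirzebruch~\cite{Ati,Hir,Kod}, and the version considered in~\cite{BCS}, start with a free action of a finite cyclic group $G$ on a closed surface $C$ of genus at least two, and a finite unbranched covering $f\colon B\to C$. The total space $X$ is a covering of $B\times C$ that is branched along the graphs of some of the maps $\gamma\circ f$, where $\gamma\in G$. Let $\Sigma=C/G$. The map $B\times C\to\Sigma\times\Sigma$ is an unbranched covering that sends each of these graphs onto $\Delta$. Hence both $X\to B$ and $X\to C$ are of diagonal type.

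\begin{proof}[Proof of Theorem~\ref{FLAT}]
We keep the notation of the proof of Theorem~\ref{TOPFLAT}. Equip $F$ with a smooth structure for which $v_F$ is a local diffeomorphism outside the finite set $O=v_F^{-1}(p)$. By~(\ref{lifted}) and Proposition~\ref{push_precise}, the action $\widetilde\rho$ preserves $O$ and is smooth outside $O$.

Let $o\in O$, and let $d$ be the local degree of $v_F$ at $o$. The polar chart at $p$ lifts to a polar chart at $o$ in which $v_F(\theta,t)=(d\theta,t)$. If $\widetilde\rho(\gamma)$ fixes $o$, then by~(\ref{lifted}) it is levelled at $o$, and its step is that of $\rho(u_\#(\gamma))$ at $p$. The image under $u_\#$ of the stabiliser of $o$ has finite index in $\pi_1(\Sigma,p)$. The step at $p$ is a non-zero homomorphism to $\z$, so it does not vanish on this image.

As $B$ covers $\Sigma$, its genus is at least two, and Proposition~\ref{smoothing} applies. We conclude that the monodromy of $E$ lifts to $\Diff(F)$. The genus of $F$ is also at least two. So by Theorem~\ref{classical}(\ref{cl_a}), $E$ is smoothly isomorphic to the flat bundle defined by this lift.
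\end{proof}

\end{document}
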